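\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\newtheorem{notion}[thrm]{}
\newtheorem{example}[thrm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cs}{\mathrm{C}^*}

\begin{document}
\title[Stability of amenable groups]{On the stability of certain amenable groups in the operator norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, the countable amenable groups that are flexibly stable in the operator norm are identified as the Hilbert--Schmidt stable ones, and operator norm stability is decided for the hyperbolic ascending HNN extensions of $\Z$ and $\Z^2$. In particular, the Baumslag--Solitar groups $BS(1,n)$ with $|n|\geq 2$ are stable.
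\end{abstract}
\maketitle

\section{Introduction}

A sequence of maps $\phi_k:G\to U(D_k)$ on a countable group $G$ is called an \emph{asymptotic representation} if $\|\phi_k(gh)-\phi_k(g)\phi_k(h)\|\to0$ for all $g,h\in G$, in the operator norm. It is \emph{close to representations} if there are representations $\pi_k:G\to U(D_k)$ with $\|\pi_k(g)-\phi_k(g)\|\to0$ for all $g$. When this always happens, $G$ is called \emph{stable} (or matricially stable). More generally, $G$ is \emph{flexibly stable} if one can always find representations $\pi_k$ of dimension $D_k'$ with $D_k'/D_k\to1$, and isometries $V_k:\C^{D_k}\to\C^{D_k'}$, such that $\|V_k^*\pi_k(g)V_k-\phi_k(g)\|\to0$. Replacing the operator norm by the normalized Hilbert--Schmidt norm throughout the definition of stability gives \emph{Hilbert--Schmidt stability}.

In 1983, Voiculescu \cite{V} showed that $\Z^2$ is not stable. His example is detected by a winding number \cite{EL}, and Gong--Lin \cite{GL} and Eilers--Loring--Pedersen \cite{ELP2} proved that there is no other obstruction. The Klein bottle group is stable \cite{ELP1}. These two groups are the cases $n=1$ and $n=-1$ of
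$$
BS(1,n)=\langle a,t\mid tat^{-1}=a^n\rangle .
$$
Eilers--Shulman--S{\o}rensen \cite{ESS} decided stability for the crystallographic groups and for certain other Baumslag--Solitar groups. Dadarlat \cite{D2} proved that an amenable group with $H^{2j}(G;\Q)\neq0$ for some $j\geq1$ is never stable, but this obstruction is absent from $BS(1,n)$ when $n\neq1$. In the positive direction, Willett \cite{W} treated certain Baumslag--Solitar groups and many three-manifold groups, in a weak sense that allows an auxiliary representation to be added. As far as we know, the following problem has remained open for every $n$ in question.

\smallskip
\underline{Stability Problem 1}: Is $BS(1,n)$ stable when $|n|\geq2$?
\smallskip

In 2026, Lubotzky and Salomon \cite{LS} proved that $\Z^2$ is flexibly stable. They note that an enlargement of unrestricted size always suffices for nuclear residually finite dimensional $\Cs$-algebras. They also give finitely generated groups for which such an enlargement suffices and a negligible one does not. Their results lead to a second problem.

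\smallskip
\underline{Stability Problem 2}: Which amenable groups are flexibly stable?
\smallskip

We answer both problems. For Problem 2 we borrow the general shape of a decomposition of An, Liu and Zhang \cite{ALZ}, which has its origin in \cite{EG}. In order to classify inductive limits, they use real rank zero to cut the spectrum of a connecting map along thin walls. The map splits into a part with finite dimensional image and a small remainder, and finite dimensional representations absorb the lifting obstruction carried by the remainder. An asymptotic representation is a homomorphism into an ultraproduct of matrix algebras. This algebra has real rank zero, so similar cuts are available.

For Problem 2, the remainder is small in dimension (Theorem \ref{dec1}), and it is absorbed by adding a few finite dimensional representations (Theorem \ref{flexlift}). For Problem 1, nothing may be added. There we choose walls that are disjoint from their own translates (Lemma \ref{walls}). What remains after cutting is a gluing unitary, which is absorbed by long towers (Theorem \ref{reglue}). Finally, the spectral points are moved onto periodic orbits.

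An integer matrix $M$ of size $r$ will be called \emph{hyperbolic} if $\det M\neq0$ and $M$ has no eigenvalue of modulus one. Put
$$
G_M=\langle \Z^r,\,t\mid tat^{-1}=Ma\ \text{ for }a\in\Z^r\rangle .
$$
Our main results are these two theorems.

\smallskip
{\bf Theorem \ref{main1}}\,\, A countable amenable group is flexibly stable in the operator norm if and only if it is Hilbert--Schmidt stable.

\smallskip
{\bf Theorem \ref{main2}}\,\, Let $M$ be hyperbolic of size one or two. Then $G_M$ is stable if and only if $\det M\neq1$. If $\det M=1$, the winding number of the two generators of $\Z^2$ is the only obstruction.
\smallskip

The first theorem covers all $\Z^d$ and all finitely generated virtually nilpotent groups. For $\Z^d$ we also obtain a polynomial rate. The second theorem covers $BS(1,n)$ for $|n|\geq2$, as well as the fundamental groups of torus bundles with hyperbolic monodromy.

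We do not know what happens for matrices of size three or more. Our construction of the walls uses dimension at most two in an essential way. The proof of Theorem \ref{main2} also gives no rate.

\section{Preliminaries}

\begin{notion}\label{ultra}
Fix a free ultrafilter $\omega$ on $\mathbb N$ and positive integers $D_k$. Let $\M=\prod_\omega M_{D_k}(\C)$ be the norm ultraproduct, let $\tr_\omega$ be the limit of the normalized traces, and put
$$
\J=\{x\in\M:\tr_\omega(x^*x)=0\}.
$$
Unitaries of $\M$ and of $\M/\J$ lift to sequences of unitary matrices. Finite families of projections in $\M$ with sum $1$ lift to families of the same kind. By a \emph{diagonal argument} we mean the $\varepsilon$-test of \cite[Lemma 3.1]{KR}: a countable system of conditions on sequences has an exact solution along $\omega$ once each of its finite parts has approximate solutions.
\end{notion}

\begin{definition}
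Let $A$ be a separable unital $\Cs$-algebra and $\phi:A\to\M$ a unital homomorphism.

(i) $\phi$ is \emph{liftable} if it is induced by unital representations $A\to M_{D_k}(\C)$.

(ii) $\phi$ is \emph{flexibly liftable} if for every finite set $F\subset A$ and $\varepsilon>0$ there are unital representations $\pi_k:A\to M_{D_k'}(\C)$ and isometries $V_k:\C^{D_k}\to\C^{D'_k}$ such that $\lim_\omega D'_k/D_k=1$ and
$$
\|(V_k^*\pi_k(a)V_k)_k-\phi(a)\|<\varepsilon,\quad\forall\,a\in F.
$$

(iii) A tracial state on $A$ is \emph{approximable} if it is a weak$^*$ limit of normalized traces of finite dimensional representations.
\end{definition}

\begin{notion}\label{reduction}
By a diagonal argument, a pointwise limit of liftable homomorphisms is liftable.

An asymptotic representation $(\phi_k)$ of $G=\{g_1,g_2,\dots\}$ induces a homomorphism $\Cs(G)\to\M$ for every $\omega$. Put
$$
d_k=\inf_{\pi,V}\Big(\frac{\dim\pi}{D_k}-1+\sum_j2^{-j}\|V^*\pi(g_j)V-\phi_k(g_j)\|\Big),
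$$
where $\pi$ runs over the finite dimensional representations and $V$ over the isometries. We have $d_k\to0$ exactly when $\lim_\omega d_k=0$ for all $\omega$. Hence $G$ is flexibly stable if and only if all the induced homomorphisms are flexibly liftable. In the same way, $(\phi_k)$ is close to representations if and only if the induced homomorphism is liftable for every $\omega$.
\end{notion}

\begin{notion}
Let $T$ be a homeomorphism of a compact metric space $X$. A \emph{covariant pair} $(\phi,b)$ consists of a unital homomorphism $\phi:C(X)\to\M$ and a unitary $b\in\M$ with
$$
b\phi(f)b^*=\phi(f\circ T^{-1}),\quad\forall\,f\in C(X).
$$
This is the same as a unital homomorphism $C(X)\rtimes_T\Z\to\M$. We call the pair liftable if that homomorphism is liftable.
\end{notion}

\begin{definition}
$T$ has \emph{periodic shadowing} if for every $\varepsilon>0$ there is $\delta>0$ with the following property. Whenever $q\geq1$ and points $x_i$ $(i\in\Z/q\Z)$ satisfy $d(Tx_i,x_{i+1})<\delta$, there is $x\in X$ with $T^qx=x$ and $d(T^ix,x_i)<\varepsilon$ for all $i$.
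\end{definition}

\begin{notion}\label{groups}
Let $M$ be hyperbolic of size $r$, and let its transpose $N$ act on $\T^r=\R^r/\Z^r$. The group $G_M$ is the semidirect product of the abelian group $\bigcup_jt^j\Z^rt^{-j}$ by $\Z$. Restricting a character to each of the subgroups $t^j\Z^rt^{-j}$ identifies the dual of this abelian group with
$$
X_M=\{z\in(\T^r)^{\Z}:\ z_{j+1}=Nz_j\ \text{for all }j\}.
$$
With $(Tz)_j=z_{j+1}$ we get $\Cs(G_M)=C(X_M)\rtimes_T\Z$, where $b$ corresponds to $t^{-1}$. The space $X_M$ is an inverse limit of $r$-tori, so $\dim X_M\leq r$. Since $\det(N^q-1)\neq0$, there are only finitely many periodic points of each period $q$.
\end{notion}

The known results that we need in this setting are collected below. The second is stated in its source for sequence algebras, and the present form follows by passing to a subsequence.

\begin{thrm}\label{known}
$(1)$ {\rm(Connes \cite{C}; see \cite[Section 1]{S})} Let $A$ be separable, unital and nuclear. Two unital homomorphisms $A\to\M/\J$ that induce the same trace are unitarily equivalent.

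$(2)$ {\rm(A case of the main theorem of \cite{EnS})} If $X$ is compact and metrizable with $\dim X\leq1$, every unital homomorphism $C(X)\to\M$ is liftable.

$(3)$ {\rm(\cite[Theorem A]{TWW} together with \cite{Tu})} If $G$ is countable and amenable, every faithful tracial state on $\Cs(G)$ is quasidiagonal. In particular, it is the pointwise limit of $\tr\circ\phi_k$ for some asymptotic representation $(\phi_k)$ of $G$.

$(4)$ {\rm(\cite{HS})} A countable amenable group $G$ is Hilbert--Schmidt stable if and only if every tracial state on $\Cs(G)$ is approximable.
\end{thrm}

\section{Decomposition theorem}

We start with $\Z^d$, where the walls are found by counting eigenvalues as in \cite[Lemma 4.1]{ALZ}. This case is not used later, but it shows the mechanism and gives a rate.

\begin{prop}\label{rate}
For each $d$ there is a constant $C$ with the following property. Let $0<\delta\leq1$ and $\varepsilon=C\delta^{1/(5d+9)}$. If $U_1,\dots,U_d\in U(n)$ satisfy $\|[U_i,U_j]\|\leq\delta$, then there are commuting unitaries $W_1,\dots,W_d$ of size $n'\leq(1+\varepsilon)n$ and an isometry $V:\C^n\to\C^{n'}$ such that $\|V^*W_lV-U_l\|\leq\varepsilon$ for all $l$.
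\end{prop}
\begin{proof}
All implied constants depend only on $d$. Put $m=\lfloor\delta^{-1/(5d+9)}\rfloor$ and $L=m^{d+1}$. We may assume that $m$ is large, because the assertion is trivial when $\varepsilon\geq2$.

Cut the unit circle into $mL$ equal open arcs, and sort them into $L$ families of $m$ equally spaced arcs. For each $l$, some family contains at most $n/L$ eigenvalues of $U_l$. Call its members the walls of $U_l$. Choose smooth functions $g_{l,1},\dots,g_{l,m}$ with values in $[0,1]$ such that $\sum_jg_{l,j}^2=1$ and $\|g_{l,j}''\|_\infty=O((mL)^2)$. Choose them so that $g_{l,j}$ takes only the values $0$ and $1$ outside the walls, and is supported within $O(1/m)$ of a point $\zeta_{l,j}$ of the circle.

For a unitary $U$, Fourier expansion gives $\|[g(U),Y]\|=O(\|g''\|_\infty\|[U,Y]\|)$. Applying this twice, we see that the matrices $g_{l,j}(U_l)$ commute up to $O((mL)^4\delta)=O(1/L)$. Write $a_{l,j}=g_{l,j}(U_l)^2$, and for $s\in\{1,\dots,m\}^d$ put
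$$
G_s=g_{d,s_d}(U_d)\cdots g_{1,s_1}(U_1),\qquad E_s=G_s^*G_s .
$$
Then $\sum_sE_s=1$ and $E_s=a_{1,s_1}\cdots a_{d,s_d}+O(1/L)$. Hence
$$
\sum_s\zeta_{l,s_l}E_s=U_l+O(1/m).
$$

Each $a_{l,j}-a_{l,j}^2$ has rank at most $n/L$. By telescoping, $E_s-E_s^2$ is within $O(1/L)$ of a matrix of rank at most $dn/L$. So, for a suitable $\gamma=O(1/L)$, each $E_s$ has at most $dn/L$ eigenvalues in $(\gamma,1-\gamma)$. Obtain $E_s'$ from $E_s$ by replacing the eigenvalues in $[0,\gamma]$ by zero. Then
$$
\sum_s\operatorname{rank}E_s'\leq\frac{n}{1-\gamma}+\frac{m^d\,dn}{L}=(1+O(1/m))\,n .
$$
On $\bigoplus_s\operatorname{ran}E_s'$, let $W_l=\bigoplus_s\zeta_{l,s_l}$, and let $V_0$ be the column $((E_s')^{1/2})_s$. We have $V_0^*V_0=1+O(1/m)$ and $V_0^*W_lV_0=U_l+O(1/m)$. Take $V=V_0(V_0^*V_0)^{-1/2}$.
\end{proof}

For a general nuclear algebra, Connes' theorem replaces the counting, and a quasicentral approximate unit plays the part of the walls. This use of approximate units follows \cite{KR}. The result is our counterpart of \cite[Theorem 4.7]{ALZ}.

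\begin{thrm}\label{dec1}
Let $A$ be separable, unital and nuclear, and let $\phi:A\to\M$ be a unital homomorphism such that $\tr_\omega\circ\phi$ is approximable. Let $F\subset A$ be finite and $\varepsilon>0$. Then there are a homomorphism $\nu:A\to\M$, a positive contraction $c\in\M$, a projection $q\in\M$ and a completely positive contraction $\lambda:A\to q\M q$ such that

$(1)$ $\nu$ is induced by homomorphisms $\nu_k:A\to M_{D_k}(\C)$, not necessarily unital;

$(2)$ $\tr_\omega(q)=0$;

$(3)$ $\|\phi(a)-c\nu(a)c-\lambda(a)\|<\varepsilon$ for all $a\in F$.
\end{thrm}
\begin{proof}
If $\lim_\omega D_k<\infty$, then $\M$ is a matrix algebra, and we take $\nu=\phi$, $c=1$, $q=0$.

Otherwise, choose representations $\sigma_m$ of dimension $d_m$ whose normalized traces converge to $\tr_\omega\circ\phi$. Choose $m(k)$ with $\lim_\omega m(k)=\infty$ and $\lim_\omega d_{m(k)}/D_k=0$. Let $\nu_k$ be the sum of as many copies of $\sigma_{m(k)}$ as fit into $M_{D_k}(\C)$, completed by zeros. Modulo $\J$, the induced map $\nu$ is unital and has the same trace as $\phi$. By Theorem \ref{known}(1), we may conjugate the $\nu_k$ so that $\phi(a)-\nu(a)\in\J$ for all $a\in A$.

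Let $e$ run through an approximate unit of $\J$ that is quasicentral in $\M$, and put $c=(1-e)^{1/2}$. For every $a\in A$,
$$
\|c(\phi(a)-\nu(a))c\|\to0,\qquad\|\phi(a)-c\phi(a)c-e^{1/2}\phi(a)e^{1/2}\|\to0 .
$$
So (3) holds for some $e$, with $\lambda(a)=e^{1/2}\phi(a)e^{1/2}$.

Lift this $e$ to positive contractions $e_k$. Put $t_k=\tr(e_k)$, so that $\lim_\omega t_k=0$, and let $q_k$ be the spectral projection of $e_k$ for $(\sqrt{t_k},1]$. Then $\tr(q_k)\leq\sqrt{t_k}$ and $\|e_k-q_ke_k\|\leq\sqrt{t_k}$. Thus $q=(q_k)$ satisfies (2), and $\lambda$ takes values in $q\M q$.
\end{proof}

When no enlargement is allowed, we need a decomposition by projections that is compatible with the dynamics.

\begin{definition}\label{defdec}
Let $(\phi,b)$ be a covariant pair for $(X,T)$, and let $\{U_s\}_{s\in S}$ be a finite open cover of $X$. A \emph{decomposition} of $(\phi,b)$ subordinate to this cover is a family of projections $p_s\in\M$ with sum $1$ such that

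(i) $p_s$ commutes with $\phi(C(X))$, and $p_s\phi(f)=0$ whenever $f$ vanishes on $U_s$;

(ii) the projections $b^{-j}p_sb^j$ $(j\in\Z,\ s\in S)$ commute with each other.
\end{definition}

\begin{notion}
Let $x_s\in U_s$. Condition (i) gives $\|p_s\phi(f)\|\leq\sup_{U_s}|f|$, and therefore
\begin{equation}\label{approx}
\Big\|\phi(f)-\sum_sf(x_s)p_s\Big\|\leq\max_s\sup_{x\in U_s}|f(x)-f(x_s)| .
\end{equation}
Moreover,
\begin{equation}\label{forbid}
p_{s'}bp_s=0\quad\text{if}\quad T\overline{U_s}\cap\overline{U_{s'}}=\varnothing .
\end{equation}
Indeed, take $f$ equal to $1$ on $U_s$ and to $0$ on $T^{-1}U_{s'}$. Then $p_{s'}bp_s=p_{s'}b\phi(f)p_s=p_{s'}\phi(f\circ T^{-1})bp_s=0$.
\end{notion}

The next lemma is a general position statement of the kind used by Kulesza \cite{Ku}.

\begin{lem}\label{walls}
Suppose that $\dim X\leq1$ and that $T$ has finitely many periodic points of each period. Let $\{U_s\}_{s\in S}$ be a finite open cover and $K\geq1$. Then there are a closed set $W\subset X$ and a Borel map $\ell:X\to S$ such that

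$(1)$ $x\in U_{\ell(x)}$ for all $x\in X$;

$(2)$ $\ell$ is locally constant on $X\setminus W$;

$(3)$ $W\cap T^jW=\varnothing$ for $0<j\leq K$.
\end{lem}
\begin{proof}
We use the following fact. If $Z\subset X$ is compact with $\dim Z\leq0$, and a compact set $C$ lies in an open set $V$, then there is an open set $O$ with $C\subset O\subset\overline O\subset V$ whose boundary misses $Z$ and has dimension at most zero. To see this, take a $\sigma$-compact set $Z_0$ such that $Z_0$ and $X\setminus Z_0$ have dimension at most zero. The sum theorem gives $\dim(Z\cup Z_0)\leq0$, and the separation theorem gives $O$ with $\partial O\cap(Z\cup Z_0)=\varnothing$; see \cite[Chapter 1]{En}.

First choose an open cover $\{O_s\}$ with $O_s\subset U_s$ such that the compact set $W_0=\bigcup_s\partial O_s$ contains no point of period at most $K$. Cover $W_0$ by open sets $V_1,\dots,V_m$ such that $V_i\cap T^jV_i=\varnothing$ for $0<j\leq K$, and such that each $V_i$ lies in some $U_{s(i)}$. Choose compact sets $C_i\subset V_i$ that cover $W_0$.

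Now choose open sets $O_1',\dots,O_m'$ in turn, with $C_i\subset O_i'\subset\overline{O_i'}\subset V_i$. We require that $\partial O_i'$ has dimension at most zero and misses
$$
\bigcup_{i'<i}\ \bigcup_{|j|\leq K}T^j\partial O'_{i'} .
$$
Then $W=\bigcup_i\partial O_i'$ satisfies (3).

If $x\in\bigcup_iO_i'$, put $\ell(x)=s(i)$ for the least $i$ with $x\in O_i'$. Otherwise, let $\ell(x)$ be the first $s$, in a fixed ordering of $S$, with $x\in O_s$. Then (1) holds. Near a point $x\notin W$, membership in each $O_i'$ is constant. If $x$ lies in none of the $O_i'$, then $x\notin W_0$, so membership in each $O_s$ is also constant near $x$. This proves (2).
\end{proof}

Suppose that $\phi:C(X)\to\M$ is liftable, and fix a lift $(\phi_k)$. For a bounded Borel function $g$, put $\widehat\phi(g)=(\phi_k(g))_k$. This defines a homomorphism that extends $\phi$. It need not be covariant, but disjoint walls make up for this.

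\begin{lem}\label{commute}
Let $(\phi,b)$ be a covariant pair with $\phi$ liftable. Let $W$ be a closed set with $W\cap T^jW=\varnothing$, and let $g,g'$ be bounded Borel functions that are continuous on $X\setminus W$. Then $y=\widehat\phi(g)$ commutes with $y'=b^j\widehat\phi(g')b^{-j}$.
\end{lem}
\begin{proof}
Both elements commute with $\phi(C(X))$. Choose $f\in C(X)$ with $f=0$ on $W$ and $f=1$ on $T^jW$. The functions $gf$ and $g'\cdot((1-f)\circ T^j)$ are continuous. Hence $y\phi(f)$ and $y'\phi(1-f)$ lie in $\phi(C(X))$, and
$$
[y,y']=[y\phi(f),y']+[y,y'\phi(1-f)]=0 .\qedhere
$$
\end{proof}

These two lemmas yield the second decomposition theorem.

\begin{thrm}\label{dec2}
Suppose that $\dim X\leq1$ and that $T$ has finitely many periodic points of each period. Then every covariant pair has a decomposition subordinate to any given finite open cover.
\end{thrm}
\begin{proof}
By Theorem \ref{known}(2), $\phi$ is liftable. Given $K$, take $\ell$ from Lemma \ref{walls}, and put $p_s=\widehat\phi(1_{\ell^{-1}(s)})$. These projections have sum $1$ and satisfy condition (i) of Definition \ref{defdec}. By Lemma \ref{commute}, $p_s$ commutes with $b^jp_{s'}b^{-j}$ for $|j|\leq K$. Since $C(X)$ is separable, a diagonal argument gives one family that works for all $K$.
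\end{proof}

\section{The invariant and lifting}

In this section $M$ has size two, and an obstruction appears.

\begin{notion}
For unitary matrices $u,v$ with $\|uv-vu\|<2$, the \emph{winding number} is the integer
$$
w(u,v)=\frac1{2\pi i}\operatorname{Tr}\log(uvu^*v^*).
$$
Rank embeds $\mathrm K_0(\M)$ in the ultrapower of $\Z$, so this group is torsion free. Let $\beta$ be the Bott element of $\mathrm K_0(C(\T^2))$. Let $\psi:C(\T^2)\to\M$ be a unital homomorphism, and lift the images of the two coordinate unitaries to $(u_k)$ and $(v_k)$. Then $\psi_*(\beta)$ is, up to sign, the class of the sequence $w(u_k,v_k)$; see \cite{EL,E}.
\end{notion}

\begin{thrm}[\cite{GL}, \cite{ELP2}]\label{torus}
A unital homomorphism $\psi:C(\T^2)\to\M$ is liftable if and only if $\psi_*(\beta)=0$.
\end{thrm}

Let $(\phi,b)$ be a covariant pair for $(X_M,T)$. Let $\psi_j:C(\T^2)\to\M$ be the restriction of $\phi$ to the functions of $z_j$, and put $w(\phi)=(\psi_0)_*(\beta)$.

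\begin{lem}\label{fibre}
We have $(\det M-1)\,w(\phi)=0$. If $w(\phi)=0$, then $\phi:C(X_M)\to\M$ is liftable.
\end{lem}
\begin{proof}
Covariance gives $\psi_j=b^{-j}\psi_0(\cdot)b^j$, so $(\psi_j)_*(\beta)=w(\phi)$ for all $j$. On the other hand, $\psi_1(f)=\psi_0(f\circ N)$, and $N$ multiplies $\beta$ by $\det M$. This proves the first assertion.

If $w(\phi)=0$, then every $\psi_{-m}$ is liftable by Theorem \ref{torus}. The map $z\mapsto z_{-m}$ is onto $\T^2$, so a finite dimensional representation of the functions of $z_{-m}$ extends to $C(X_M)$. These subalgebras increase with $m$ and have dense union. Thus $\phi$ is a pointwise limit of liftable homomorphisms.
\end{proof}

Once $\phi$ is liftable, we can lower the dimension of the spectrum by replacing points with circles. Puncturing a two dimensional spectrum is familiar from \cite{FR} and \cite{ELP2}. Here it is done along a whole orbit.

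\begin{lem}\label{blowup}
Let $(\phi,b)$ be a covariant pair for $(X_M,T)$ with $\phi$ liftable. Then there are a system $(\widetilde X,\widetilde T)$, an equivariant continuous map $\widetilde X\to X_M$, and a covariant pair $(\widetilde\phi,b)$ for $(\widetilde X,\widetilde T)$ such that

$(1)$ $\phi$ is the composition of $\widetilde\phi$ with $C(X_M)\to C(\widetilde X)$;

$(2)$ $\widetilde T$ has finitely many periodic points of each period;

$(3)$ $\dim\widetilde X\leq1$.
\end{lem}
\begin{proof}
No eigenvalue of $N$ is a root of unity, so $N$ is mixing on $\T^2$. For every nonempty open set $V$ and every $i_0$, the set $\bigcup_{i\geq i_0}N^iV$ is therefore open and dense. By Baire's theorem, there is a point $c\in\T^2$ that is not periodic and such that
\begin{equation}\label{dense}
\bigcup_{i\geq i_0}N^{-i}(c)\ \text{ is dense in }\T^2\text{ for every }i_0\geq0 .
\end{equation}
Take a complex coordinate $\zeta$ centred at $c$. Choose a bounded function $g$ on $\T^2$ that is continuous away from $c$, equals $\zeta/|\zeta|$ in a punctured neighbourhood of $c$, and has $g(c)=1$. Note that $|g|$ is continuous. Define
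$$
\widetilde X=\{(z,w)\in X_M\times\C^{\Z}:\ w_j=g(z_j)\text{ if }z_j\neq c,\ \ |w_j|=1\text{ if }z_j=c\}.
$$
This is a compact metrizable space. Let $\widetilde T$ shift both sequences. A periodic point $z$ has no coordinate equal to $c$, so it has exactly one preimage in $\widetilde X$. This gives (2).

Put $\gamma(z)=g(z_0)$ and $y_j=b^{-j}\widehat\phi(\gamma)b^j$. The function $\gamma$ is continuous outside $W=\{z:z_0=c\}$. The translates of $W$ are pairwise disjoint, because $c$ is not periodic. By Lemma \ref{commute}, the $y_j$, their adjoints and $\phi(C(X_M))$ generate a commutative $\Cs$-algebra. We have
$$
y_j^*y_j=\phi(|\gamma|^2\circ T^j),\qquad y_j\phi(f)=\phi((\gamma\circ T^j)f)\quad\text{if }f=0\text{ on }\{z_j=c\}.
$$
So every character of this algebra determines a point of $\widetilde X$. We obtain a homomorphism $\widetilde\phi:C(\widetilde X)\to\M$ that satisfies (1) and sends $w_j$ to $y_j$. It is covariant because $by_jb^*=y_{j-1}$.

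For (3), it suffices to map $\widetilde X$ to graphs with arbitrarily small fibres. Let $\pi_m(z,w)=(z_j,w_j)_{|j|\leq m}$. The fibres of $\pi_m$ are small when $m$ is large. The finite sets $N^{-i}(c)$ are pairwise disjoint, and $N$ is a local homeomorphism. Hence $\pi_m$ takes values in the compact surface with boundary $\Sigma_m$ obtained from the torus of the coordinate $z_{-m}$ by replacing each point of $\bigcup_{0\leq i\leq2m}N^{-i}(c)$ with a circle.

Triangulate $\Sigma_m$ finely, and let $\Delta$ be a triangle. By (\ref{dense}), its interior contains a point $a$ with $N^ia=c$ for some $i>2m$. Near $a$, use polar coordinates for $\zeta\circ N^i$. The angular coordinate is $w_{i-m}$, which is continuous on all of $\widetilde X$. Replacing the radial coordinate $\varrho$ by $\max(\varrho,\varrho_0)$, for a small $\varrho_0>0$, therefore turns $\pi_m$ into a continuous map $\pi_m^{-1}(\Delta)\to\Delta\setminus\{a\}$. Compose it with a retraction of $\Delta\setminus\{a\}$ onto $\partial\Delta$.

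These maps agree with $\pi_m$ over the edges, so they define a continuous map $\rho$ from $\widetilde X$ to the one-skeleton. For each $x\in\widetilde X$, the points $\rho(x)$ and $\pi_m(x)$ lie in a common triangle. So the fibres of $\rho$ are small when $m$ is large and the triangulation is fine.
\end{proof}

Applying Theorem \ref{dec2} to $\widetilde X$, with covers pulled back from $X_M$, we obtain

\begin{cor}\label{dec3}
A covariant pair for $(X_M,T)$ with $w(\phi)=0$ has a decomposition subordinate to any given finite open cover.
\end{cor}

The obstruction does occur when $\det M=1$. This follows from \cite{D2}, and it can also be seen from the classical Weil representation.

\begin{example}\label{weil}
Let $M=(m_{ij})$ have determinant $1$. Let $u,v$ be the clock and shift matrices of size $k\geq3$, so that $uv=e^{2\pi i/k}vu$ and $u^k=v^k=1$. These relations determine a pair of unitaries of size $k$ up to unitary equivalence. The matrices $u'=u^{m_{11}}v^{m_{21}}$ and $v'=u^{m_{12}}v^{m_{22}}$ satisfy the same commutation relation, and their $k$th powers are scalars. After multiplication by scalars within $\pi/k$ of $1$, they satisfy all three relations. Hence there is a unitary $t$ with
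$$
\|tut^*-u'\|\leq\pi/k,\qquad\|tvt^*-v'\|\leq\pi/k .
$$
This defines an asymptotic representation of $G_M$. It has $w(u,v)=1$, so it is not close to representations.
\end{example}

\section{Existence theorem}

We now construct the representations. The first lemma dilates a remainder with a multiplicity that does not depend on the remainder. Factoring through finite dimensional representations in this way goes back to \cite{D1}.

\begin{lem}\label{dilate}
Let $A$ be separable, unital, nuclear and residually finite dimensional. Let $F\subset A$ be finite and $\varepsilon>0$. There is a unital representation $\sigma:A\to M_n(\C)$ with the following property. For every unital $\Cs$-algebra $B$ and every completely positive contraction $\lambda:A\to B$, there is a column $W\in M_{n^2,1}(B)$ such that
$$
\|W^*(1_n\otimes\sigma(a)\otimes1_B)W-\lambda(a)\|<\varepsilon,\quad\forall\,a\in F .
$$
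\end{lem}
\begin{proof}
By nuclearity there are unital completely positive maps $\alpha:A\to M_s(\C)$ and $\alpha':M_s(\C)\to A$ with $\|\alpha'\alpha(a)-a\|<\varepsilon/2$ on $F$. Let $\Pi$ be a faithful direct sum of finite dimensional representations, each repeated infinitely often. Its image contains no nonzero compact operator. By Glimm's lemma \cite[Section 1.7]{BO}, there is an isometry $v$ with $\|v^*\Pi(a)v-\alpha(a)\|<\varepsilon/2$ on $F$. After a small perturbation, the range of $v$ lies in finitely many summands. Let $\sigma:A\to M_n(\C)$ be their sum, and put $\gamma(x)=\alpha'(v^*xv)$. Then $\|\gamma\sigma(a)-a\|<\varepsilon$ on $F$.

Given $\lambda$, the matrix $(\lambda\gamma(e_{ij}))_{i,j}\in M_n(B)$ is positive. Write it as $Y^*Y$, and let $W$ be the column formed by all the entries $Y_{lj}$. Then
$$
\lambda\gamma(x)=\sum_{l,i,j}Y_{li}^*x_{ij}Y_{lj}=W^*(1_n\otimes x\otimes1_B)W .\qedhere
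$$
\end{proof}

\begin{thrm}\label{flexlift}
Let $A$ be separable, unital, nuclear and residually finite dimensional. A unital homomorphism $\phi:A\to\M$ is flexibly liftable if and only if $\tr_\omega\circ\phi$ is approximable.
\end{thrm}
\begin{proof}
For a representation $\pi$ of dimension $D'$ and an isometry $V:\C^D\to\C^{D'}$, we have
$$
|\tr\pi(a)-\tr(V^*\pi(a)V)|\leq2\|a\|(1-D/D').
$$
This proves necessity, which holds for every $A$.

For sufficiency, let $F$ be a finite set of contractions containing $1$, and let $\varepsilon>0$ be small. Take $\nu,c,q,\lambda$ from Theorem \ref{dec1}. Lift $q$ to projections of rank $R_k$, so that $\lim_\omega R_k/D_k=0$. Apply Lemma \ref{dilate} with $B=q\M q$. Let $\pi_k$ be the direct sum of $\nu_k$, restricted to the range of $\nu_k(1)$, and $nR_k$ copies of $\sigma$. Its dimension $D_k'$ is at most $D_k+n^2R_k$.

Lift the column with entries $\nu(1)c$ and $W$ to operators $Z_k:\C^{D_k}\to\C^{D_k'}$. Then
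$$
\|(Z_k^*\pi_k(a)Z_k)_k-\phi(a)\|<2\varepsilon,\quad\forall\,a\in F .
$$
Taking $a=1$ gives $\|Z_k^*Z_k-1\|<2\varepsilon$ for $\omega$-almost all $k$. The isometries $V_k=Z_k(Z_k^*Z_k)^{-1/2}$ therefore give the same approximation with error $O(\varepsilon)$. Their existence also shows that $D_k'\geq D_k$, and so $\lim_\omega D_k'/D_k=1$.
\end{proof}

Without enlargement, the representations will be carried by periodic orbits. These are supplied by a standard form of the closing lemma.

\begin{lem}\label{shadow}
If $M$ is hyperbolic, then $(X_M,T)$ has periodic shadowing.
\end{lem}
\begin{proof}
Let $x^{(i)}$, $i\in\Z/q\Z$, satisfy $d(Tx^{(i)},x^{(i+1)})<\delta$, and put $y_i=x^{(i)}_0\in\T^r$. Fix $J$. If $\delta$ is small, uniform continuity shows that $y_{i+j}$ is close to $x^{(i)}_j$ for $|j|\leq J$, uniformly in $i$ and $q$. In particular, $y_{i+1}-Ny_i$ is represented by a uniformly small $q$-periodic sequence $\xi_i\in\R^r$.

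Since $N$ has no eigenvalue of modulus one, the operator $(\eta_i)\mapsto(\eta_{i+1}-N\eta_i)$ is invertible on $\ell^\infty(\Z,\R^r)$. Its inverse commutes with the shift. So there is a uniformly small $q$-periodic sequence $(\eta_i)$ with $\eta_{i+1}-N\eta_i=\xi_i$. The sequence $z_i=y_i-\eta_i$ is a point of $X_M$ with $T^qz=z$. For $|j|\leq J$, the coordinate $(T^iz)_j$ is close to $x^{(i)}_j$. Choosing first $J$ large and then $\delta$ small proves the lemma.
\end{proof}

\section{Uniqueness results}

In this section we show that, up to approximate unitary equivalence, it does not matter how long towers are glued together. This allows us to replace the given gluing by a permutation. The first lemma is Berg's technique \cite{B}, whose use for crossed products goes back to Pimsner \cite{Pi} and Putnam \cite{Pu}.

\begin{lem}\label{berg}
Let $b$ be a unitary on a finite dimensional Hilbert space, and let $\{p_s\}$ be projections with sum $1$. Let $H_0=\bigoplus_uH_u$ be a subspace such that $H_0,bH_0,\dots,b^LH_0$ are mutually orthogonal. Suppose that each $b^iH_u$ $(0\leq i\leq L)$ lies in the range of some $p_s$. Let $U$ be a unitary that preserves each $H_u$ and is the identity on $H_0^\perp$. Then there is a unitary $v$ commuting with all $p_s$ such that
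$$
\|v^*Ubv-b\|\leq\pi/L .
$$
\end{lem}
\begin{proof}
Choose a function $R$ of $U$ that is unitary, with $R^L=U$ and $\|R-1\|\leq\pi/L$. Let $v$ be $b^iR^{L-i}b^{-i}$ on $b^iH_0$ for $0\leq i\leq L$, and the identity on the orthogonal complement of these spaces. It preserves each $b^iH_u$, so it commutes with all $p_s$.

If $\xi\in b^iH_0$ with $0\leq i<L$, then $v^*Ubv\xi=(b^{i+1}Rb^{-i-1})b\xi$. If $\xi$ is orthogonal to these $L$ spaces, then $v\xi=\xi$ and $vb\xi=Ub\xi$, so $v^*Ubv\xi=b\xi$. Thus $v^*Ubvb^*$ is a direct sum of conjugates of $R|_{H_0}$ and an identity operator.
\end{proof}

Towers of bounded height cannot cover a short periodic orbit. The next lemma isolates such orbits in \emph{cores}, whose entrance and exit look alike. Its first step is Krieger's marker construction \cite{Kr}.

Let $S$ be a finite set, $Y=S^{\Z}$, and $(\sigma y)_j=y_{j+1}$. Fix $L\geq1$. Let $P\subset Y$ be the finite set of points of period at most $L$, and choose a base point $z^O$ in each orbit $O\subset P$.

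\begin{lem}\label{markers}
There are a clopen set $\Omega\subset Y$, finitely many clopen sets $B_\tau$ with integers $h_\tau\geq1$, clopen sets $C_z$ for $z\in P$, and clopen sets $I_O,E_O$ for the orbits $O\subset P$, such that the following hold.

$(1)$ $\Omega\cap\sigma^j\Omega=\varnothing$ for $0<j\leq L$.

$(2)$ The sets $\sigma^iB_\tau$ $(0\leq i<h_\tau)$ and $C_z$ partition $Y$, and $y_0$ is constant on each of them.

$(3)$ $\Omega=\bigsqcup_\tau B_\tau\sqcup\bigsqcup_OI_O=\bigsqcup_\tau\sigma^{h_\tau}B_\tau\sqcup\bigsqcup_OE_O$.

$(4)$ The word $y_{[0,L]}$ is constant on each of the sets $B_\tau$, $\sigma^{h_\tau}B_\tau$ and $I_O\cup E_O$.

$(5)$ $I_O\subset C_{z^O}$. For $z\in O$, we have $\sigma C_z=C_{\sigma z}$ if $\sigma z\neq z^O$, and $\sigma C_z=(C_{z^O}\setminus I_O)\sqcup E_O$ if $\sigma z=z^O$.
\end{lem}
\begin{proof}
Call a position $j$ of $y\in Y$ \emph{periodic} if the word $y_{[j-L,j+L]}$ has a period at most $L$. Two points of $P$ that agree in $2L$ consecutive places are equal. So a periodic position $j$ has a unique \emph{phase} $z\in P$ with $y_{[j-L,j+L]}=z_{[-L,L]}$. If $j+1$ is also periodic, its phase is $\sigma z$.

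List as $W_1,\dots,W_a$ the cylinder sets given by the words on $[-L,L]$ that have no period at most $L$. Each satisfies $W_i\cap\sigma^jW_i=\varnothing$ for $0<j\leq L$. Put $K_0=\varnothing$ and
$$
K_i=K_{i-1}\cup\Big(W_i\setminus\bigcup_{|j|\leq L}\sigma^jK_{i-1}\Big).
$$
Mark the position $j$ if $\sigma^jy\in K_a$. These marks are at nonperiodic positions and are more than $L$ apart. Every nonperiodic position is within $L$ of one of them.

A \emph{run} is a maximal interval of periodic positions. Its phases lie in one orbit $O$. Consider a run, possibly infinite, with at least $6L$ positions. If it has a first position $f$, mark as its \emph{entrance} the first position of phase $z^O$ in $[f+L,f+2L)$. If it has a last position $f'$, mark as its \emph{exit} the last position of phase $z^O$ in $(f'-2L,f'-L]$. Its \emph{core} consists of the positions from the entrance up to, but not including, the exit. A missing entrance or exit imposes no restriction. All marks, old and new, are more than $L$ apart.

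Let $\Omega$ be the set of $y$ for which position $0$ is a mark. Let $I_O$ and $E_O$ be the sets for which it is an entrance or an exit of phase $z^O$, respectively. Let $C_z$ be the set for which it is a core position of phase $z$. Each condition depends on finitely many coordinates, so these sets are clopen. Properties (1) and (5) hold by construction, and $y_{[0,L]}=z^O_{[0,L]}$ on $I_O\cup E_O$.

A position outside the cores is within $6L$ of a nonperiodic position, hence within $7L$ of a mark. So the positions outside the cores are partitioned into intervals $[j,j')$ of bounded length, where $j<j'$ are consecutive marks. The left ends $j$ are exactly the marks that are not entrances. The right ends $j'$ are exactly the marks that are not exits. Partition $\Omega\setminus\bigcup_OI_O$ into clopen sets $B_\tau$ on which the return time $h_\tau$ to $\Omega$ and the word $y_{[0,h_\tau+L]}$ are constant. This gives (2), (3) and (4).
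\end{proof}

\begin{thrm}\label{reglue}
Let $b\in\M$ be a unitary, and let $\{p_s\}_{s\in S}$ be projections with sum $1$ such that all $b^{-j}p_sb^j$ commute. Let $L\geq1$. There are lifts $(p_{s,k})_k$ and $(b_k)_k$, by projections with sum $1$ and by unitaries, with the following property. For $\omega$-almost all $k$ there are a unitary $b_k'$ and a commutative $*$-subalgebra $\mathcal N_k\subset M_{D_k}(\C)$ such that
$$
\|b_k'-b_k\|\leq\pi/L,\qquad p_{s,k}\in\mathcal N_k\ \ (s\in S),\qquad b_k'\mathcal N_k(b_k')^*=\mathcal N_k .
$$
\end{thrm}
\begin{proof}
There is a unital homomorphism $\Phi:C(Y)\to\M$ that sends the characteristic function of $\{y_j=s\}$ to $b^{-j}p_sb^j$. It satisfies $b\Phi(1_E)b^*=\Phi(1_{\sigma E})$ for every clopen set $E$.

Take the sets of Lemma \ref{markers}, and put $\Omega_u=\{y\in\Omega:y_{[0,L]}=u\}$ for $u\in S^{L+1}$. Let $\mathcal E$ be a finite Boolean algebra of clopen sets that contains the sets $\{y_0=s\}$, the sets named in that lemma, and the sets $\sigma^i\Omega_u$ for $0\leq i\leq L$. Lift $\Phi$ to representations on the finite Boolean algebra generated by $\mathcal E\cup\sigma\mathcal E$, and write $[E]_k$ for the lift of $\Phi(1_E)$. Put $p_{s,k}=[\{y_0=s\}]_k$.

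Let $(b_k^0)$ be any unitary lift of $b$. The sum of the operators $[\sigma E]_kb_k^0[E]_k$ over the atoms $E$ of $\mathcal E$ is also a lift of $b$. Taking polar parts, we get a unitary lift $(b_k)$ such that, for $\omega$-almost all $k$,
$$
b_k[E]_kb_k^*=[\sigma E]_k,\quad\forall\,E\in\mathcal E .
$$
Fix such a $k$, drop it from the notation, and let $H(E)$ be the range of $[E]$.

Choose an orthonormal basis of each $H(B_\tau)$, and transport it by $b^i$ to $H(\sigma^iB_\tau)$ for $0\leq i\leq h_\tau$. Call the resulting vectors \emph{tower vectors} if $i<h_\tau$, \emph{departures} if $i=0$, and \emph{arrivals} if $i=h_\tau$.

By (3) and (4) of Lemma \ref{markers}, each $H(\Omega_u)$ is the orthogonal sum of a span of departures and certain spaces $H(I_O)$. It is also the orthogonal sum of a span of arrivals and the spaces $H(E_O)$, for the same orbits $O$. By (5), the set $C=\bigcup_{z\in O}C_z$ satisfies $\sigma C=(C\setminus I_O)\sqcup E_O$. Since $H(\sigma C)=bH(C)$, we get
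$$
\dim H(I_O)=\dim H(E_O).
$$
Hence each $H(\Omega_u)$ contains as many arrivals as departures. We can therefore choose a unitary $U$ that is the identity on $H(\Omega)^\perp$, preserves each $H(\Omega_u)$, maps $H(E_O)$ onto $H(I_O)$, and maps the arrivals bijectively to the departures.

The unitary $Ub$ permutes the tower vectors, and it maps $H(C_z)$ onto $H(C_{\sigma z})$ for every $z\in P$. So it normalizes the commutative algebra $\mathcal N$ spanned by the $[C_z]$ and the rank one projections onto the tower vectors. By (2), $\mathcal N$ contains every $p_s$.

By (1), Lemma \ref{berg} applies with $H_u=H(\Omega_u)$, since $b^iH_u=H(\sigma^i\Omega_u)$ lies in the range of $p_{u_i}$. With the resulting unitary $v$, take $b_k'=v^*Ubv$ and $\mathcal N_k=v^*\mathcal Nv$.
\end{proof}

\section{Stability}

Theorem \ref{flexlift} and Theorem \ref{known} give the answer to Problem 2.

\begin{thrm}\label{main1}
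For a countable amenable group $G$, the following are equivalent.

$(1)$ $G$ is flexibly stable in the operator norm.

$(2)$ $G$ is Hilbert--Schmidt stable.

$(3)$ Every tracial state on $\Cs(G)$ is approximable.
\end{thrm}
\begin{proof}
Conditions (2) and (3) are equivalent by Theorem \ref{known}(4). Since $G$ is amenable, $\Cs(G)$ is nuclear and its canonical trace $\tau_0$ is faithful.

Assume (3). A positive element that vanishes in all finite dimensional representations vanishes under $\tau_0$, so $\Cs(G)$ is residually finite dimensional. Now (1) follows from Theorem \ref{flexlift} and \ref{reduction}.

Assume (1), and let $\tau$ be a tracial state. For $0<s<1$, the trace $(1-s)\tau+s\tau_0$ is faithful. By Theorem \ref{known}(3), it is the limit trace of an asymptotic representation. By (1) and the necessity part of Theorem \ref{flexlift}, it is approximable. Letting $s\to0$ proves (3).
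\end{proof}

Countable abelian groups satisfy (3). Finitely generated virtually nilpotent groups are Hilbert--Schmidt stable by \cite{LV} and \cite{EcS}. Hence we have

\begin{cor}
All countable abelian groups and all finitely generated virtually nilpotent groups are flexibly stable in the operator norm.
\end{cor}

We turn to Problem 1.

\begin{thrm}\label{dyn}
Suppose that $T$ has periodic shadowing. If a covariant pair $(\phi,b)$ has a decomposition subordinate to every finite open cover, then it is liftable.
\end{thrm}
\begin{proof}
Let $F\subset C(X)$ be finite and $\varepsilon>0$. Choose $\eta>0$ such that $|f(x)-f(x')|<\varepsilon$ for $f\in F$ whenever $d(x,x')\leq\eta$. Let $\delta$ correspond to $\eta$ in the definition of periodic shadowing. Choose a finite cover by nonempty open sets $U_s$ of diameter less than $\eta$, and points $x_s\in U_s$. Take the cover so fine that
$$
T\overline{U_s}\cap\overline{U_{s'}}\neq\varnothing\quad\Longrightarrow\quad d(Tx_s,x_{s'})<\delta .
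$$
Let $\{p_s\}$ be a subordinate decomposition, and apply Theorem \ref{reglue} with $\pi/L<\min(\varepsilon,1/2)$. By (\ref{forbid}), for $\omega$-almost all $k$ we have $\|p_{s',k}b_kp_{s,k}\|<1/2$ whenever $T\overline{U_s}\cap\overline{U_{s'}}=\varnothing$.

Fix such a $k$. Conjugation by $b_k'$ permutes the minimal projections of $\mathcal N_k$. Let $e_i$, $i\in\Z/q\Z$, be a cycle of this permutation, with $b_k'e_i(b_k')^*=e_{i+1}$ and $e_i\leq p_{s_i,k}$. Then
$$
\|p_{s_{i+1},k}\,b_k\,p_{s_i,k}\|\geq\|e_{i+1}b_k'e_i\|-\pi/L>1/2 .
$$
It follows that $d(Tx_{s_i},x_{s_{i+1}})<\delta$ for all $i$. So there is $x\in X$ with $T^qx=x$ and $d(T^ix,x_{s_i})<\eta$. On the range of $\sum_ie_i$, define
$$
\pi_k(f)=\sum_if(T^ix)e_i .
$$

Doing this for every cycle gives a unital representation $\pi_k$ of $C(X)$ with $b_k'\pi_k(f)(b_k')^*=\pi_k(f\circ T^{-1})$. For $f\in F$, it satisfies $\|\pi_k(f)-\sum_sf(x_s)p_{s,k}\|<\varepsilon$. By (\ref{approx}), the liftable pair defined by $(\pi_k,b_k')$ is within $2\varepsilon$ of $(\phi,b)$ on $F$ and on the unitary generator. Hence $(\phi,b)$ is a pointwise limit of liftable homomorphisms, and so it is liftable.
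\end{proof}

Together with Theorem \ref{dec2}, this gives

\begin{cor}\label{dim1}
Suppose that $\dim X\leq1$, and that $T$ has periodic shadowing and finitely many periodic points of each period. Then every unital homomorphism $C(X)\rtimes_T\Z\to\M$ is liftable.
\end{cor}

We can now prove the second main theorem.

\begin{thrm}\label{main2}
Let $M$ be a hyperbolic integer matrix of size one or two. Then $G_M$ is stable if and only if $\det M\neq1$.

If $\det M=1$, and $a_1,a_2$ is the standard basis of $\Z^2$, then an asymptotic representation $(\phi_k)$ of $G_M$ is close to representations if and only if $w(\phi_k(a_1),\phi_k(a_2))=0$ for all large $k$.
\end{thrm}
\begin{proof}
By \ref{reduction} and \ref{groups}, we have to decide which covariant pairs for $(X_M,T)$ are liftable. This system has periodic shadowing by Lemma \ref{shadow}.

If $M$ has size one, then $\det M\neq1$, and every pair is liftable by Corollary \ref{dim1}.

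Let $M$ have size two. A pair with $w(\phi)=0$ is liftable by Corollary \ref{dec3} and Theorem \ref{dyn}. Conversely, a liftable pair has $w(\phi)=0$ by Theorem \ref{torus}. For an asymptotic representation, $w(\phi)$ vanishes for every $\omega$ exactly when the winding numbers vanish for all large $k$. This proves the second assertion.

If $\det M\neq1$, then $w(\phi)=0$ always holds, by Lemma \ref{fibre} and because $\mathrm K_0(\M)$ is torsion free. So $G_M$ is stable. If $\det M=1$, then $G_M$ is not stable, by Example \ref{weil}.
\end{proof}

Adding the known cases $n=1$ \cite{V} and $n=-1$ \cite{ELP1} completes the picture for the solvable Baumslag--Solitar groups.

\begin{cor}
For $n\neq0$, the group $BS(1,n)$ is stable if and only if $n\neq1$. Explicitly, for $n\neq0,1$ and $\varepsilon>0$ there is $\delta>0$, independent of the matrix size, with the following property. If unitary matrices $a,t$ satisfy $\|tat^{-1}-a^n\|<\delta$, then there are unitaries $a',t'$ of the same size with
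$$
t'a'(t')^{-1}=(a')^n,\qquad\|a-a'\|<\varepsilon,\qquad\|t-t'\|<\varepsilon .
$$
\end{cor}

Finally, we obtain a converse to Dadarlat's theorem for torus bundles.

\begin{cor}
For $M\in GL_2(\Z)$, the group $G=\Z^2\rtimes_M\Z$ is stable if and only if $H^2(G;\Q)=0$.
\end{cor}
\begin{proof}
Necessity is the theorem of \cite{D2} quoted in the introduction. By the Wang sequence, $H^2(G;\Q)=0$ means that $\det M=-1$ and that $1$ is not an eigenvalue of $M$. The eigenvalues are then real numbers $\mu$ and $-1/\mu$ with $|\mu|\neq1$. So $M$ is hyperbolic, and Theorem \ref{main2} applies.
\end{proof}

\end{document}
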